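\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{C}[Th]{Corollary}
\newtheorem{D}[Th]{Definition}
\newtheorem{R}[Th]{Remark}
\newtheorem{E}[Th]{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\vol}{\operatorname{vol}}
\title{A Characterization of Metric Spaces with the Universal Lipschitz Extension Property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A metric space $U$ is universal if Banach-valued Lipschitz functions on its subspaces extend linearly, with a uniformly bounded loss, to all metric spaces containing these subspaces. A.~and Yu.~Brudnyi proved this for finite direct sums of Gromov hyperbolic spaces of bounded geometry. We characterize all universal spaces. It is necessary and sufficient that real functions extend linearly between finite subsets of $U$ with a bounded constant $\lambda(U)$. The universal extension constant is then $O(\lambda(U)^4)$, and the exponent $4$ is optimal. An equivalent geometric condition is a fractional version of finite Nagata dimension. It follows that universality is preserved by finite direct sums. We also determine which Gromov hyperbolic spaces are universal.
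\end{abstract}

\section{Formulation of Main Results}

We begin with the extension constants to be compared.

For a metric space $(M,d)$ and a real Banach space $X$, let $Lip(M,X)$ be the space of Lipschitz maps $f:M\to X$, with the Lipschitz constant $L(f)$ as its seminorm. For a nonempty $S\subset M$, let $\lambda(S,M;X)$ be the infimum of the norms of the linear extension operators $Lip(S,X)\to Lip(M,X)$. Open balls are denoted by $B_r(x)$, and $c_0,c_1,\dots$ are positive numerical constants. A bijection is a {\em $C$-isometry} if it and its inverse are $C$-Lipschitz. The {\em direct sum} $\oplus_{i=1}^NU_i$ is the product of the spaces $(U_i,d_i)$ with the metric $\max_id_i$.

\begin{D}
For a metric space $U$ set
$$
c(U):=\sup\lambda(S,M;X),
$$
where $X$ runs over all Banach spaces, $M$ over all metric spaces, and $S$ over the subspaces of $M$ isometric to subspaces of $U$. The space $U$ is universal if $c(U)<\infty$. Set also
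$$
\lambda(U):=\sup\{\lambda(S,F;\RR)\ :\ S\subset F\subset U,\ F\ \text{finite}\}.
$$
For a one-point space both constants are taken to be $1$.
\end{D}

Clearly $1\le\lambda(U)\le c(U)$. The constant $\lambda(U)$ involves only scalar functions and only points of $U$. By [BB1, Corollary 2.2] it coincides with the linear extension constant studied in that paper.

The main theorem of [BB2] asserts that finite direct sums of Gromov hyperbolic spaces of bounded geometry are universal. Lee and Naor [LN] proved universality for doubling spaces and, more generally, for spaces with padded random partitions at all scales. Both classes of examples have finite Nagata dimension, and every space of finite Nagata dimension is universal by the theorem of Lang and Schlichenmaier [LS]; quantitative versions are due to Naor and Silberman [NS] and Basso [Bs]. For extension inside $U$, Lee and Naor bounded the constant by the separation modulus of $U$; see also [N]. All these results give sufficient conditions. Our main result shows that the obvious necessary condition is already sufficient.

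\begin{Th}\label{main}
A metric space $U$ is universal if and only if $\lambda(U)<\infty$, and
\begin{equation}\label{four}
\lambda(U)\le c(U)\le c_0\,\lambda(U)^4 .
\end{equation}
More generally, for arbitrary metric spaces $U_1,\dots,U_N$,
\begin{equation}\label{sum}
c\Big(\bigoplus_{i=1}^NU_i\Big)\le c_0\Big(\sum_{i=1}^N\lambda(U_i)^8\Big)^{1/2}.
\end{equation}
In particular, a finite direct sum is universal if and only if every summand is.
\end{Th}

No separability or completeness is assumed. Inequality (\ref{four}) is sharp up to the value of $c_0$:

\begin{Th}\label{sharp}
For every $t\ge1$ there is a finite metric space $U_t$ such that
$$
\lambda(U_t)\le c_1t\qquad\text{and}\qquad c(U_t)\ge t^4/8 .
$$
The lower bound holds already for real-valued functions.
\end{Th}

\begin{R}
{\rm The order $\sqrt N$ in (\ref{sum}) is sharp as well. Indeed, $\lambda(\oplus_{i=1}^NU_i)\ge c_2\sqrt N$ whenever every $U_i$ contains a nontrivial geodesic segment [BB1, Theorem 2.4]. For direct sums of $N$ nontrivial metric trees that theorem places $\lambda$ between constant multiples of $\sqrt N$ and $N$. By (\ref{sum}), both $\lambda$ and $c$ are of order $\sqrt N$ in this case. For $\ell_\infty^N$ this order was found by Naor [N].}
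\end{R}

\begin{C}\label{normed}
Every $n$-dimensional normed space $E$ satisfies $\lambda(E)\ge c_3n^{1/4}$.
\end{C}

The same lower bound follows for the nonlinear Banach-valued extension modulus $e(E)$ of [N]. Indeed, $\lambda\le e$, as one sees by extending the embedding of a finite set into its Lipschitz-free space. Naor [N, Theorem 1] obtained $e(E)\ge n^c$ with an unspecified $c>0$; the exponent $1/4$ for Euclidean spaces is due to Mendel and Naor [MN]. We do not determine the order of $\lambda(\ell_2^n)$, which lies between $n^{1/4}$ and $n^{1/2}$.

To describe universal spaces geometrically we need two notions.

\begin{D}
A $\Delta$-bounded partition of unity on $U$ is a family $\varphi=(\varphi_i)_{i\in I}$ of nonnegative functions such that $\sum_i\varphi_i=1$ and every set $\{\varphi_i>0\}$ has diameter at most $\Delta$. It is a $(\Delta,\ell)$-partition if, in addition,
$$
\|\varphi(x)-\varphi(y)\|_1\le\ell\,d(x,y),\qquad x,y\in U.
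$$
We denote by $\sigma(U)$ the infimum of those $\sigma\ge1$ for which $U$ has a $(\Delta,\sigma/\Delta)$-partition for every $\Delta>0$.

The space $U$ is exact if for all $r,\epsilon>0$ there are $\Delta$ and a $\Delta$-bounded partition of unity with $\|\varphi(x)-\varphi(y)\|_1\le\epsilon$ whenever $d(x,y)\le r$.
\end{D}

Exactness is the version of Yu's property A introduced in [DG]. The constant $\sigma(U)$ is comparable to the separation modulus of $U$, defined through random partitions of finite subsets as in [AM]. In one direction, a random partition gives the functions $\varphi_A(x):=\mathbb P(A\text{ is the cluster of }x)$, and Lemma \ref{compact} below applies. The other direction, which we do not use, is the rounding procedure of [KT].

\begin{D}
An $(r,\Delta,D)$-cover of $U$ is a family of sets $A_\omega\subset U$ of diameter at most $\Delta$, with weights $w_\omega>0$, such that for every $x\in U$
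\begin{equation}\label{cover}
\sum_{\omega:\ x\in A_\omega}w_\omega\ge1,\qquad\sum_{\omega:\ d(x,A_\omega)<r}w_\omega\le D .
\end{equation}
For $K,D\ge1$ we write $U\in\cN(K,D)$ if $U$ has an $(r,Kr,D)$-cover for every $r>0$.
\end{D}

If all weights are required to be $1$, this is the condition of finite Nagata dimension. Theorem \ref{main} rests on the following result.

\begin{Th}\label{chain}
\begin{itemize}
\item[(a)] Every metric space satisfies $\sigma(U)\le192\,\lambda(U)^2$.
\item[(b)] If $\sigma(U)<\sigma<\infty$, then $U\in\cN(40\sigma^2,64)$.
\item[(c)] Let $U_i\in\cN(K_i,D_i)$, $1\le i\le N$, and let $S\subset M$ be $C$-isometric to a subspace of $\oplus_{i=1}^NU_i$. Then for every Banach space $X$
$$
\lambda(S,M;X)\le c_4C^2\Big(\sum_{i=1}^NK_i^2\log_2^2(4D_i)\Big)^{1/2}.
$$
\end{itemize}
Consequently, $U$ is universal if and only if $\sigma(U)<\infty$, and if and only if $U\in\cN(K,D)$ for some $K,D$.
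\end{Th}

The weights cannot be dispensed with. Aliaga and Medina [AM] constructed a space of infinite Nagata dimension and finite separation modulus, and by Theorem \ref{chain} this space is universal.

We now return to hyperbolic spaces. A geodesic space is {\em $\delta$-hyperbolic} if every point on a side of a geodesic triangle is at distance at most $\delta$ from one of the other two sides. The next theorem replaces bounded geometry by necessary and sufficient conditions.

\begin{Th}\label{hyp}
For a $\delta$-hyperbolic geodesic space $U$ the following are equivalent.
\begin{itemize}
\item[(i)] $U$ is universal.
\item[(ii)] $U$ is exact, and $\sup_{x\in U}\lambda(B_R(x))<\infty$ for every $R>0$.
\item[(iii)] There are $K,D\ge1$ such that $U$ has an $(r,Kr,D)$-cover for all $0<r\le2\delta+1$.
\end{itemize}
\end{Th}

\begin{E}
{\rm (a) Let $U$ be geodesic and of bounded geometry in the sense of [BB2]: for some $R,C,n$, all balls of radius $R$ are $C$-isometric to subsets of $\RR^n$. Then (iii) holds. Take the balls of radius $r$ about the points of a maximal $r$-separated set, with weights $1$. We need to bound the number of centers in $B_{2r}(x)$. For $2r\le R$ this is a comparison of volumes in $\RR^n$. For $R/2<r\le2\delta+1$, the ball $B_{2r}(x)$ is covered by boundedly many balls of radius $R/4$, since $U$ is geodesic, and each of these contains at most one center. Thus Theorems \ref{main} and \ref{hyp} contain the main theorem of [BB2].

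(b) A hyperbolic graph with unit edges and arbitrary degrees is universal if and only if it is exact. Indeed, its balls of radius $R$ belong to $\cN(20R+4,D)$ with a numerical $D$. For $r\le1/10$ use the balls of radius $2r$ about the vertices, and cut the rest of each edge into intervals of length between $r$ and $2r$. For larger $r$ use a single set.

(c) Neither condition in (ii) can be omitted. The unit ball of $\ell_2$ is hyperbolic and exact, being bounded, but is not universal by Corollary \ref{normed}. Next, let $\Gamma$ be a connected graph that is not exact, for instance a chain of expanders. The combinatorial horoball over $\Gamma$ is a hyperbolic graph that contains $\Gamma$ coarsely [GM]. Hence it is not exact, although it satisfies the second condition in (ii).}
\end{E}

\begin{R}
{\rm The new steps are parts (a) and (b) of Theorem \ref{chain} and the spaces of Theorem \ref{sharp}. Part (c) follows the Whitney-type constructions of [JLS], [LN], [LS] and [Bs]. The use of high powers of distance functions in it comes from [JLS], and the gain of a square root for products is modelled on Naor's treatment of $\ell_\infty^n$ [N]. Nets were used as obstructions to extension in particular spaces in [JLS], [MN] and [NR]. For discrete spaces of bounded geometry, a qualitative relative of Lemma \ref{two} is the known equivalence of property A and metric sparsification; see [Sa]. The projection used in Theorem \ref{hyp} is the standard one from the dimension theory of hyperbolic spaces. Grothendieck's inequality is applied to the derivative of an extension, for a different problem, in [PT].}
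\end{R}

\section{Proofs of Theorems \ref{main} and \ref{hyp} and Corollary \ref{normed}}

In this section we assume Theorem \ref{chain}. We first prove a lemma that is also used in its proof. The lemma turns two partitions of unity, which control only pairs of points, into a cover, which controls whole balls. The cover is obtained by a majority vote.

\begin{Lm}\label{two}
Let $\varphi$ and $\psi$ be partitions of unity on $U$ which are $\Delta_1$-bounded and $\Delta_2$-bounded, respectively. Assume that
$$
\|\varphi(x)-\varphi(y)\|_1\le\tfrac14\ \text{ if } d(x,y)\le r,\qquad
\|\psi(x)-\psi(y)\|_1\le\tfrac18\ \text{ if } d(x,y)\le\Delta_1 .
$$
Then $U$ has an $(r,\Delta_2+2\Delta_1,64)$-cover.
\end{Lm}
{\bf Proof.} Discard the $\varphi_i$ that vanish identically, and choose $x_i$ with $\varphi_i(x_i)>0$. For every index $j$ of $\psi$ and every $\tau\in\{2^k:k\in\mathbb Z\}$ put
$$
u_{j,\tau}(x):=\sum_{i:\ \psi_j(x_i)\ge\tau}\varphi_i(x),\qquad
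A_{j,\tau}:=\{u_{j,\tau}\ge\tfrac12\},\qquad w_{j,\tau}:=8\tau .
$$
Every point of $A_{j,\tau}$ is within $\Delta_1$ of some $x_i\in\{\psi_j>0\}$. Hence the diameter of $A_{j,\tau}$ is at most $\Delta_2+2\Delta_1$.

If $d(x,A_{j,\tau})<r$, then $u_{j,\tau}(x)\ge1/4$. Therefore the second sum in (\ref{cover}) is at most
$$
32\sum_{j,\tau}\tau u_{j,\tau}(x)=32\sum_i\varphi_i(x)\sum_j\ \sum_{\tau\le\psi_j(x_i)}\tau
\le64\sum_i\varphi_i(x)\sum_j\psi_j(x_i)=64 .
$$

To bound the first sum, fix $x$. For each $j$ with $\psi_j(x)>0$ let $\tau_j$ be the power of $2$ in $(\psi_j(x)/4,\psi_j(x)/2]$. Call $j$ bad if $x\notin A_{j,\tau_j}$, and good otherwise. For a bad $j$, the indices $i$ with $\psi_j(x_i)<\psi_j(x)/2$ carry more than half of the mass of $\varphi(x)$, so
$$
\sum_i\varphi_i(x)\,|\psi_j(x)-\psi_j(x_i)|\ge\psi_j(x)/4 .
$$
Sum over the bad $j$. Since $d(x,x_i)\le\Delta_1$ whenever $\varphi_i(x)>0$, the left-hand sides add up to at most $1/8$. Thus $\sum_{j\text{ bad}}\psi_j(x)\le1/2$, and
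$$
\sum_{j\text{ good}}w_{j,\tau_j}\ge2\sum_{j\text{ good}}\psi_j(x)\ge1 .\qquad\Box
$$

\noindent{\bf Proof of Theorem \ref{main}.} We may assume that all $\lambda(U_i)$ are finite. Parts (a) and (b) of Theorem \ref{chain} give $U_i\in\cN(40\cdot193^2\lambda(U_i)^4,64)$. Part (c) with $C=1$ now yields (\ref{sum}), and (\ref{four}) is the case $N=1$. Finally, every summand is isometric to a subspace of the direct sum, so it is universal if the sum is.\quad$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{hyp}.} Put $r_0:=2\delta+1$.

(i)$\Rightarrow$(ii). We have $\lambda(B_R(x))\le\lambda(U)<\infty$. Moreover, $\sigma(U)<\infty$ by Theorem \ref{chain}(a), and this implies exactness.

(ii)$\Rightarrow$(iii). Applying exactness twice and then Lemma \ref{two}, we get an $(r_0,\Delta_0,64)$-cover $(A_\omega,w_\omega)$ with some $\Delta_0<\infty$. Each $A_\omega$ lies in a ball of radius $\Delta_0+1$. By Theorem \ref{chain}(a),(b), $A_\omega\in\cN(K,64)$ with $K$ independent of $\omega$.

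Given $r\le r_0$, choose a $(2r,2Kr,64)$-cover $(A_{\omega\nu},w_{\omega\nu})_\nu$ of every $A_\omega$, and give $A_{\omega\nu}$ the weight $w_\omega w_{\omega\nu}$. The first inequality in (\ref{cover}) is clear. For the second, fix $x\in U$. For each $\omega$ with $d(x,A_\omega)<r$ choose $y_\omega\in A_\omega\cap B_r(x)$. If $d(x,A_{\omega\nu})<r$, then $d(y_\omega,A_{\omega\nu})<2r$. Hence the total weight of such sets is at most $64^2$, and we have an $(r,2Kr,64^2)$-cover.

(iii)$\Rightarrow$(i). By Theorem \ref{chain}(c) it suffices to construct an $(r,(K+8)r,3D+1)$-cover for every $r>r_0$. Fix $o\in U$, write $|x|:=d(o,x)$, and choose a geodesic segment $[o,x]$ for every $x$. For integers $k\ge3$ set
$$
Z_k:=\{x: kr\le|x|<(k+1)r\}.
$$
For $x\in Z_k$ let $\pi_k(x)$ be the point of $[o,x]$ at distance $(k-3)r$ from $o$. We claim that
\begin{equation}\label{proj}
y,y'\in Z_k,\quad d(y,y')<2r\quad\Longrightarrow\quad d(\pi_k(y),\pi_k(y'))\le2\delta .
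\end{equation}
Indeed, every point of a segment $[y,y']$ is farther than $(k-2)r$ from $o$, hence farther than $r>\delta$ from $\pi_k(y)$. So $\pi_k(y)$ is within $\delta$ of some $z\in[o,y']$. Then $\big||z|-(k-3)r\big|\le\delta$, that is, $d(z,\pi_k(y'))\le\delta$. This proves (\ref{proj}).

Let $(A_\omega,w_\omega)$ be an $(r_0,Kr_0,D)$-cover. Take the ball $B_{3r}(o)$ with weight $1$ and the sets $\pi_k^{-1}(A_\omega)\subset Z_k$ with weights $w_\omega$. Their diameters are at most $Kr_0+8r$, and the first inequality in (\ref{cover}) holds. A ball $B_r(x)$ meets at most three of the $Z_k$. For each of them fix $y\in Z_k\cap B_r(x)$. If $\pi_k^{-1}(A_\omega)$ meets $B_r(x)$, then $d(\pi_k(y),A_\omega)\le2\delta<r_0$ by (\ref{proj}). These $\omega$ have total weight at most $D$, so the second sum in (\ref{cover}) is at most $3D+1$.\quad$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{normed}.} We may assume $\lambda(E)<\infty$. Then $E$ has a $(1,K,64)$-cover by nonempty sets $A_\omega$, with $K=40\cdot193^2\lambda(E)^4$. This cover is countable, by (\ref{cover}) applied to the points of a countable dense set. Let $B$ be the open unit ball. The closure $\overline A_\omega$ lies in a closed ball of radius $K$, so the Brunn--Minkowski inequality gives
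$$
\vol(A_\omega+B)\ge(1+1/K)^n\vol(\overline A_\omega).
$$
Multiply by $w_\omega$ and sum over the sets meeting $aB$. By (\ref{cover}),
$$
64\vol((a+K+1)B)\ge(1+1/K)^n\vol(aB).
$$
Letting $a\to\infty$ we get $(1+1/K)^n\le64$. Hence $n\le2K\ln64$.\quad$\Box$

\section{Proof of Theorem \ref{chain}}

The proof has three parts. We first extract partitions of unity from extension operators, which gives (a) and (b). We then construct an extension operator from partitions of unity on neighbourhoods of $S$. Finally, we obtain such partitions from covers.

Two elementary inequalities will be used repeatedly. For nonzero vectors in a normed space,
\begin{equation}\label{norm}
\Big\|\frac u{\|u\|}-\frac v{\|v\|}\Big\|\le\frac{2\|u-v\|}{\|u\|}.
\end{equation}
Next, let $\xi^i,\eta^i$, $1\le i\le N$, be unit vectors with nonnegative coordinates in $\ell_2(\Omega_i)$. Put $\xi:=\otimes_i\xi^i$ and $\eta:=\otimes_i\eta^i$, and let $\xi^2,\eta^2$ be their coordinatewise squares. These are probability vectors on $\prod_i\Omega_i$, and
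\begin{equation}\label{tensor}
\|\xi^2-\eta^2\|_1\le2\|\xi-\eta\|_2\le2\Big(\sum_i\|\xi^i-\eta^i\|_2^2\Big)^{1/2}.
\end{equation}
The first step is the Cauchy--Schwarz inequality. The second follows from $1-\prod_i\langle\xi^i,\eta^i\rangle\le\sum_i(1-\langle\xi^i,\eta^i\rangle)$.

\bigskip
\noindent{\bf A. \underline{From extension operators to partitions of unity}}

\begin{Lm}\label{net}
Let $S$ be a finite $r$-separated subset of $M$ such that $d(x,S)\le r$ for all $x\in M$. If $L\ge1$ and $\lambda(S,M;\RR)<L$, then $M$ has an $(8Lr,12L/r)$-partition indexed by $S$.
\end{Lm}
{\bf Proof.} Let $T$ be an extension operator of norm at most $L$, and put $a_s:=T\mathbf 1_{\{s\}}$. Then $Tf=\sum_sf(s)a_s$. Every $f:S\to\{-1,1\}$ is $2/r$-Lipschitz, so
$$
\|a(x)-a(y)\|_1\le2L\,d(x,y)/r .
$$
Let $s_x\in S$ be a point nearest to $x$. Since $a(s_x)$ is a coordinate unit vector, $\|a(x)\|_1\le1+2L\le3L$.

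The functions $a_s$ need be neither positive nor localized. We therefore set
$$
\theta_s(x):=\Big(1-\frac{d(x,s)}{4Lr}\Big)_+,\qquad b_s(x):=\theta_s(x)|a_s(x)| .
$$
For fixed $x$, the function $f_x(s):=\theta_s(x)$ is $1/(4Lr)$-Lipschitz on $S$. Hence
$$
\|b(x)\|_1\ge(Tf_x)(x)\ge f_x(s_x)-\frac{L\,d(x,s_x)}{4Lr}\ge1-\frac1{4L}-\frac14\ge\frac12 .
$$
Moreover,
$$
\|b(x)-b(y)\|_1\le\|a(x)-a(y)\|_1+\|a(y)\|_1\frac{d(x,y)}{4Lr}\le\frac{3L}r\,d(x,y).
$$
By (\ref{norm}), $\varphi:=b/\|b\|_1$ is $12L/r$-Lipschitz into $\ell_1(S)$, and $\varphi_s$ vanishes outside $B_{4Lr}(s)$.\quad$\Box$

\medskip
A limit of partitions of unity is in general only finitely additive. The next lemma restores countable additivity by means of a well-ordering.

\begin{Lm}\label{compact}
If every finite subspace of $U$ has a $(\Delta,\ell)$-partition, then $U$ has a $(2\Delta,\ell)$-partition.
\end{Lm}
{\bf Proof.} Choose a $(\Delta,\ell)$-partition $\varphi^F$ on every finite $F\subset U$. Fix an ultrafilter on the set of these $F$ that contains $\{F:F\supset T\}$ for every finite $T$. For $x\in U$ and a finite $T\subset U$ put
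$$
m_x(T):=\lim_F\ \sum_{i:\ \varphi_i^F|_T\not\equiv0}\varphi_i^F(x),
$$
the limit being taken along the ultrafilter. For an arbitrary $I\subset U$ let $m_x(I)$ be the supremum of $m_x(T)$ over finite $T\subset I$. The set function $m_x$ is monotone, $m_x(\emptyset)=0$ and $m_x(U)=1$. Also,
\begin{equation}\label{local}
m_x(I\cup\{s\})=m_x(I)\qquad\text{if } d(x,s)>\Delta .
\end{equation}
For every chain $I_0\subset I_1\subset\dots\subset I_k$ we have
\begin{equation}\label{incr}
\sum_{l=1}^k\big|(m_x(I_l)-m_x(I_{l-1}))-(m_y(I_l)-m_y(I_{l-1}))\big|\le\ell\,d(x,y).
\end{equation}
For finite sets this holds because, before passing to the limit, the increments are sums of the $\varphi_i^F$ over disjoint sets of indices. The general case follows by applying this to the sets $I_l\cap T$ and letting the finite set $T$ increase to $U$.

Now well-order $U$ and define
$$
\varphi_s(x):=m_x(\{s':s'\le s\})-m_x(\{s':s'<s\})\ge0,\qquad s\in U .
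$$
By transfinite induction, $m_x(I)=\sum_{s\in I}\varphi_s(x)$ for every initial segment $I$. The successor step is the definition of $\varphi_s$. At a limit step, every finite subset of $I$ lies in a smaller initial segment, so both sides are suprema over smaller segments. In particular, $\sum_s\varphi_s(x)=1$.

By (\ref{local}), $\varphi_s(x)=0$ if $d(x,s)>\Delta$. By (\ref{incr}), every finite partial sum of $\sum_s|\varphi_s(x)-\varphi_s(y)|$ is at most $\ell\,d(x,y)$.\quad$\Box$

\medskip
\noindent{\bf Proof of (a).} Let $L>\lambda(U)$ and $\Delta>0$, and put $r:=\Delta/(16L)$. Apply Lemma \ref{net} to a finite $F\subset U$ and a maximal $r$-separated subset of $F$. This gives a $(\Delta/2,192L^2/\Delta)$-partition of $F$. By Lemma \ref{compact}, $U$ has a $(\Delta,192L^2/\Delta)$-partition.\quad$\Box$

\medskip
\noindent{\bf Proof of (b).} Given $r>0$, put $\Delta_1:=4\sigma r$ and $\Delta_2:=8\sigma\Delta_1$. A $(\Delta_1,\sigma/\Delta_1)$-partition and a $(\Delta_2,\sigma/\Delta_2)$-partition satisfy the assumptions of Lemma \ref{two}, and $\Delta_2+2\Delta_1\le40\sigma^2r$.\quad$\Box$

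\bigskip
\noindent{\bf B. \underline{The extension operator}}

\medskip
For a nonempty $S\subset M$ write $d(p):=d(p,S)$ and $M_\rho:=\{p\in M:d(p)<\rho\}$.

\begin{Lm}\label{whitney}
Let $\Lambda\ge1$. Assume that for every $\rho>0$ the space $M_\rho$ has a $(\Delta,\ell)$-partition with
$$
\Delta\le\Lambda\rho,\qquad(\Delta+\rho)\ell\le\Lambda .
$$
Then $\lambda(S,M;X)\le72\Lambda$ for every Banach space $X$.
\end{Lm}
{\bf Proof.} Fix $\rho$ and the corresponding partition $\varphi$. For each nonzero $\varphi_i$ choose $s_i\in S$ at distance less than $\rho$ from $\{\varphi_i>0\}$. Then $d(p,s_i)\le\Delta+\rho\le2\Lambda\rho$ whenever $\varphi_i(p)>0$. Define
$$
E_\rho f(p):=\sum_i\varphi_i(p)f(s_i),\qquad p\in M_\rho .
$$
The series converges absolutely. From now on let $L(f)\le1$. Then
\begin{equation}\label{err}
\|E_\rho f(p)-f(s)\|\le2\Lambda\rho+d(p,s),\qquad s\in S .
\end{equation}
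For $p,p'\in M_\rho$ fix $i_0$ with $\varphi_{i_0}(p)>0$, and write
$$
E_\rho f(p)-E_\rho f(p')=\sum_i(\varphi_i(p)-\varphi_i(p'))(f(s_i)-f(s_{i_0})).
$$
In the nonzero terms $d(s_i,s_{i_0})\le2(\Delta+\rho)+d(p,p')$. Since $\|\varphi(p)-\varphi(p')\|_1\le\min(\ell\,d(p,p'),2)$, we obtain
\begin{equation}\label{lip}
\|E_\rho f(p)-E_\rho f(p')\|\le(2\Lambda+2)\,d(p,p')\le4\Lambda\,d(p,p').
\end{equation}

We now glue these operators together. For $k\in\mathbb Z$ let $\chi_k$ be the continuous function on $(0,\infty)$ that equals $1$ at $2^k$, vanishes outside $(2^{k-1},2^{k+1})$, and is affine on $[2^{k-1},2^k]$ and on $[2^k,2^{k+1}]$. Then $\sum_k\chi_k=1$ and $\sum_k|\chi_k'(u)|\le4/u$ almost everywhere. Put $F_k:=E_{2^{k+1}}f$ and
$$
Ef(p):=\sum_k\chi_k(d(p))F_k(p)\qquad\text{if } d(p)>0 .
$$
In the nonzero terms $d(p)<2^{k+1}<4d(p)$. On the closure of $S$ let $Ef$ be the continuous extension of $f$. Thus $E$ is a linear extension operator, and by (\ref{err})
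\begin{equation}\label{err2}
\|Ef(p)-f(s)\|\le8\Lambda d(p)+d(p,s),\qquad p\in M,\ s\in S .
\end{equation}

Let $p,p'\in M$ with $d(p')\le d(p)$. Suppose first that $d(p,p')\ge d(p)/2$. Apply (\ref{err2}) to both points and let $d(p',s)\to d(p')$. This gives
$$
\|Ef(p)-Ef(p')\|\le16\Lambda d(p)+d(p,p')+2d(p')\le(32\Lambda+5)\,d(p,p').
$$
Suppose now that $d(p,p')<d(p)/2$, so that $d(p')>d(p)/2$. For $s\in S$ we have
\begin{align*}
Ef(p)-Ef(p')={}&\sum_k\chi_k(d(p))\,(F_k(p)-F_k(p'))\\
&+\sum_k\big(\chi_k(d(p))-\chi_k(d(p'))\big)(F_k(p')-f(s)).
\end{align*}
Only indices with $d(p')<2^{k+1}<8d(p')$ occur, so all terms are defined. By (\ref{lip}) the first sum has norm at most $4\Lambda d(p,p')$. By (\ref{err}) the second has norm at most
$$
\frac{4d(p,p')}{d(p')}\big(16\Lambda d(p')+d(p',s)\big).
$$
Letting $d(p',s)\to d(p')$, we get the total bound $(68\Lambda+4)\,d(p,p')\le72\Lambda\,d(p,p')$.\quad$\Box$

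\bigskip
\noindent{\bf C. \underline{From covers to partitions of the ambient space}}

\begin{Lm}\label{ambient}
Let $(A_\omega,w_\omega)_{\omega\in\Omega}$ be weighted subsets of $S\subset M$ satisfying (\ref{cover}) at every point of $S$, with no restriction on their diameters. Let $\rho\le r/4$ and $q:=\log_2(4D)$. Then there is a $16q/r$-Lipschitz map $\xi$ from $M_\rho$ to the nonnegative unit vectors of $\ell_2(\Omega)$ such that $\xi_\omega(p)>0$ implies $d(p,A_\omega)<r/2$.
\end{Lm}
{\bf Proof.} Note that $q\ge2$, and put
$$
h_\omega(p):=w_\omega^{1/q}\big(1-2d(p,A_\omega)/r\big)_+ .
$$
For $p\in M_\rho$ choose $s\in S$ with $d(p,s)<r/4$. The first inequality in (\ref{cover}) at $s$ gives $\|h(p)\|_q\ge1/2$. The second shows that the indices with $h_\omega(p)>0$ have total weight at most $D$. Hence
$$
\|h(p)-h(p')\|_q\le(2D)^{1/q}\,\frac{2d(p,p')}r\le\frac{4d(p,p')}r .
$$
By (\ref{norm}), $g:=h/\|h\|_q$ is $16/r$-Lipschitz into $\ell_q(\Omega)$. For nonnegative unit vectors $a,b\in\ell_q(\Omega)$, the mean value theorem and H\"older's inequality give
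$$
\sum_\omega(a_\omega^{q/2}-b_\omega^{q/2})^2\le\frac{q^2}4\sum_\omega\max(a_\omega,b_\omega)^{q-2}(a_\omega-b_\omega)^2\le\frac{q^2}2\|a-b\|_q^2 .
$$
So $\xi_\omega:=g_\omega^{q/2}$ has the required properties.\quad$\Box$

\medskip
\noindent{\bf Proof of (c).} Let $s\mapsto(s_1,\dots,s_N)$ be the given $C$-isometry of $S$ onto a subspace of $\oplus_iU_i$. Put
$$
q_i:=\log_2(4D_i),\qquad Q:=\Big(\sum_iq_i^2K_i^2\Big)^{1/2},\qquad K:=\max_iK_i\le Q .
$$
Given $\rho>0$, set $\Delta:=4CK\rho$ and $r_i:=\Delta/K_i$. Choose an $(r_i,\Delta,D_i)$-cover $(A_\omega^i,w_\omega^i)_{\omega\in\Omega_i}$ of $U_i$.

The sets $\{s\in S:s_i\in A_\omega^i\}$, with the same weights, satisfy (\ref{cover}) on $S$ with $r=r_i/C\ge4\rho$ and $D=D_i$. Lemma \ref{ambient} gives maps $\xi^i:M_\rho\to\ell_2(\Omega_i)$. Define a partition of unity on $M_\rho$ by
$$
\varphi_{(\omega_1,\dots,\omega_N)}:=\prod_{i=1}^N(\xi^i_{\omega_i})^2 .
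$$
By (\ref{tensor}) its Lipschitz constant in $\ell_1$ is at most $32CQ/\Delta$.

Suppose that $\varphi_{(\omega_1,\dots,\omega_N)}$ is positive at $p$ and $p'$. Choose $s,s'\in S$ at distance less than $\rho$ from $p,p'$, respectively. For every $i$, both $s_i$ and $s_i'$ are within $C(\rho+r_i/(2C))\le r_i\le\Delta$ of $A^i_{\omega_i}$. Hence $d(s,s')\le3C\Delta$ and $d(p,p')\le4C\Delta$.

Thus $\varphi$ is a $(4C\Delta,32CQ/\Delta)$-partition of $M_\rho$. Lemma \ref{whitney} applies with $\Lambda=160C^2Q$, and (c) follows. The last assertion of the theorem follows from (a), (b), (c) and $\lambda(U)\le c(U)$.\quad$\Box$

\section{Proof of Theorem \ref{sharp}}

The example exploits a gap in high-dimensional Euclidean space. That space has good partitions of unity with supports of diameter of order $\sqrt n$, by an estimate going back to [CCGGP]. On a neighbourhood of it in $\ell_\infty$, such partitions require diameter of order $n$. A change of the metric converts this gap into a fourth power.

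Fix $t\ge1$ and an integer $n>(36t^7)^2$. Let $|\cdot|$ be the Euclidean norm of $\RR^n$, and let $V_a$ be the closed Euclidean ball of radius $a$ centered at $0$. Choose unit vectors $\theta_1,\dots,\theta_m$ forming a $1/2$-net of the sphere, and define $\iota:\RR^n\to\ell_\infty^m$ by $\iota(x):=(\langle x,\theta_j\rangle)_j$. Then
$$
|x|/2\le\|\iota(x)\|_\infty\le|x| .
$$
Put
$$
\gamma(u):=\max\Big\{\min(u,t^2),\ \min\Big(\frac{tu}{\sqrt n},t^4\Big)\Big\},\qquad u\ge0 .
$$
This function is nondecreasing and subadditive, as a maximum of two such functions. Moreover, $\gamma(u)\le u$, with equality for $u\le t^2$. Hence $d(y,y'):=\gamma(\|y-y'\|_\infty)$ is a metric on $\ell_\infty^m$.

Let $R:=6t^3\sqrt n$, and take $a>2R$ so large that $\vol V_a\le2\vol V_{a-2R}$. Let $U_t$ be a maximal subset of $\iota(V_a)$ that is $1$-separated in the norm $\|\cdot\|_\infty$. We equip this finite set with the metric $d$. It is $1$-separated in $d$ as well.

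\bigskip
\noindent{\bf A. \underline{The upper bound for $\lambda(U_t)$}}

\medskip
We show that for every $\rho>0$ the space $U_t$ has a partition as in Lemma \ref{whitney} with $\Lambda=19t$. Partitions restrict to subspaces, so this will give $\lambda(U_t)\le72\cdot19\,t$.

For $\rho\le t$ the indicator functions of points form a $(0,2)$-partition, which suffices. For $\rho\ge t^3$ the single function $1$ is a $(t^4,0)$-partition, which also suffices.

In the remaining range we have $v\le\rho\le tv$ with $v=t$ or $v=t^2$. For $k\in\mathbb Z$ let $g_k(u):=\cos(\pi(u-k)/2)$ if $|u-k|\le1$, and $g_k(u):=0$ otherwise. The map $u\mapsto(g_k(u))_k$ is a curve of speed $\pi/2$ on the unit sphere of $\ell_2(\mathbb Z)$. Define
$$
\varphi_{(k_1,\dots,k_n)}(\iota(x)):=\prod_{i=1}^ng_{k_i}(x_i/v)^2 .
$$
In the variable $x$, the supports have Euclidean diameter $2v\sqrt n$. Hence their diameters in $d$ are at most $\gamma(2v\sqrt n)\le\max(t^2,2tv)=2tv$. By (\ref{tensor}) and the inequality $v\le t^2$,
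$$
\|\varphi(y)-\varphi(y')\|_1\le\min\Big(\frac{2\pi\|y-y'\|_\infty}v,\,2\Big)\le\frac{2\pi}v\min(\|y-y'\|_\infty,t^2)\le\frac{2\pi}v\,d(y,y').
$$
So $\varphi$ is a $(2tv,2\pi/v)$-partition. Since $2tv\le2t\rho$ and $(2tv+\rho)\,2\pi/v\le6\pi t<19t$, it has the required properties.

\bigskip
\noindent{\bf B. \underline{The lower bound for $c(U_t)$}}

\medskip
Let $M$ be the union of the open unit balls of $\ell_\infty^m$ centered at the points of $U_t$, with the metric $d$. By the maximality of $U_t$, this is an open neighbourhood of the compact set $\iota(V_a)$. We claim that $\lambda(U_t,M;\RR)\ge t^4/8$.

Suppose not, and choose $L$ with $1\le\lambda(U_t,M;\RR)<L<t^4/8$. Lemma \ref{net} with $r=1$ gives an $(8L,12L)$-partition $(\varphi_s)_{s\in U_t}$ of $M$. Since $8L<t^4$, the definition of $\gamma$ shows that every set $\{\varphi_s>0\}$ has $\|\cdot\|_\infty$-diameter at most $t^3\sqrt n$. Since $\gamma(u)\le u$, the map $\varphi$ is $12L$-Lipschitz from $(M,\|\cdot\|_\infty)$ to $\ell_1$.

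Convolve $\varphi$ with a smooth probability density supported in a sufficiently small ball. This gives a smooth partition of unity $\widetilde\varphi$ near $\iota(V_a)$. Its supports have $\|\cdot\|_\infty$-diameter at most $t^3\sqrt n+2$, and its derivative satisfies $\|D\widetilde\varphi\|_{\ell_\infty\to\ell_1}\le12L$. The functions $f_s:=\widetilde\varphi_s\circ\iota$ form a smooth partition of unity on $V_a$ whose supports have Euclidean diameter at most $R$.

We use Grothendieck's inequality (see [P]): for every real matrix $T=(T_{sj})$ and all vectors $u_s,\theta_j$ in the unit ball of a Hilbert space,
$$
\sum_{s,j}T_{sj}\langle u_s,\theta_j\rangle\le2\|T\|_{\ell_\infty\to\ell_1}.
$$
Take $T:=D\widetilde\varphi(\iota(x))$. Then $\nabla f_s(x)=\sum_jT_{sj}\theta_j$, and maximizing over the $u_s$ gives
\begin{equation}\label{groth}
\sum_s|\nabla f_s(x)|\le24L\le3t^4,\qquad x\in V_a .
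\end{equation}

Let $J$ be the set of those $s$ for which $f_s(z_s)>0$ at some point $z_s\in V_{a-2R}$. For $s\in J$ the support of $f_s$ lies in $z_s+V_R$, which is inside the interior of $V_a$. Integration by parts gives
$$
n\int_{V_a}f_s\,dx=-\int_{V_a}\langle x-z_s,\nabla f_s\rangle\,dx\le R\int_{V_a}|\nabla f_s|\,dx .
$$
Sum over $s\in J$. Since $\sum_{s\in J}f_s=1$ on $V_{a-2R}$, inequality (\ref{groth}) yields
$$
n\vol V_{a-2R}\le3t^4R\vol V_a\le36t^7\sqrt n\,\vol V_{a-2R}.
$$
This contradicts the choice of $n$. Hence $c(U_t)\ge\lambda(U_t,M;\RR)\ge t^4/8$.\quad$\Box$

\begin{R}
{\rm By Theorem \ref{chain}, the constants $\lambda(U_t)$ and $\sigma(U_t)$ are of order $t$ and $t^2$, respectively. The infimum of those $K$ for which $U_t\in\cN(K,64)$ is of order $t^4$. Thus the exponents of $\lambda$, $\sigma$ and $K$ in the three parts of that theorem are all optimal.}
\end{R}

\end{document}
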